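\documentclass[aps,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\zh}{\hat{\boldsymbol{z}}}
\newcommand{\db}{\bar\partial}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Twisted ``Smoke Rings'' in Isotropic Ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional isotropic ferromagnet has smooth, exponentially localised, travelling vortex rings with every value of the Hopf invariant. Earlier evidence for such rings was numerical and covered the values $0$ and $1$. Each of our rings has a thin core that is held open by a self-trapped cloud of spin waves. We also solve exactly, at large momentum, the constrained minimisation problem through which twisted rings have been sought. Among axisymmetric configurations with non-zero Hopf invariant, the infimum of the energy is that of a collapsed ring plus free spin waves, and it is not attained.
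\end{abstract}

\maketitle

On scales much larger than the lattice spacing, a ferromagnet is described by a unit vector field $\bn(\bx,t)$ that tends to the ground state $\zh$ at infinity. With exchange as the only interaction, and in suitable units, this field obeys the Landau-Lifshitz equation
\begin{equation}\label{ll}
\partial_t\bn=\bn\times\nabla^2\bn .
\end{equation}
The motion conserves the energy $E=\frac12\int|\nabla\bn|^2d^3\bx$, the number of spin reversals $N=\int(1-n_z)\,d^3\bx$, and a momentum proportional to the first moment of the magnetic vorticity \cite{paptom}. Smooth configurations are classified by the Hopf invariant ${\cal H}$, the linking number of the preimages of two values of $\bn$.

Solitary waves with ${\cal H}\ne0$ were proposed in Refs.~\cite{dzyl,pap}. Cooper \cite{cooper} looked for them by minimising $E$ numerically, within an axisymmetric class, at fixed $N$ and fixed momentum $P$. For Eqn.~(\ref{ll}) he reported branches of vortex rings with ${\cal H}=0$ and ${\cal H}=1$, both extending to large momentum, and he left ${\cal H}\ge2$ open. Sutcliffe \cite{sutcliffe} computed an isotropic ${\cal H}=1$ ring without imposing symmetry. Rings with higher ${\cal H}$ have been found numerically when an easy-axis anisotropy is added \cite{sutcliffe,borisov}. Rigorous constructions of travelling waves are available for the easy-plane ferromagnet \cite{linwei,jlw}, and for the isotropic ferromagnet in two dimensions, where small waves bifurcate from the cubic Schr\"odinger soliton \cite{chunghan,xwei}. We know of no earlier proof that Eqn.~(\ref{ll}) has a solitary wave with ${\cal H}\neq0$.

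Here we construct such waves for {\it every} ${\cal H}$. We also show that, at large momentum, the axisymmetric minimisation problem has no solution for any ${\cal H}\neq0$, including ${\cal H}=1$.

Let $(r,\phi,z)$ be cylindrical co-ordinates. We consider configurations with an integer twist $M$,
\[
n_x+in_y=\sin\theta\,e^{i(\Phi+M\phi)},\qquad n_z=\cos\theta ,
\]
where $\theta$ and $\Phi$ depend on $(r,z)$. Write
\[
h=1-\cos\theta,\qquad e=\tfrac12\left(|\partial_r\bn|^2+|\partial_z\bn|^2\right),\qquad
J=\bn\cdot(\partial_z\bn\times\partial_r\bn)=h_z\Phi_r-h_r\Phi_z ,
\]
so that $|J|\le e$ and $2h=\sin^2\theta+h^2$. Then
\begin{equation}\label{epn}
E=2\pi\int\Big(re+\frac{M^2\sin^2\theta}{2r}\Big),\qquad P=\pi\int r^2J,\qquad N=2\pi\int rh .
\end{equation}
Unless otherwise indicated, integrals are over the half-plane $r>0$ with measure $dr\,dz$. The flux is the integer $Q=\int J/4\pi$, and ${\cal H}=MQ$ \cite{cooper}.

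Let ${\cal C}_M$ be the class of smooth configurations of twist $M$ that tend to $\zh$ at infinity and have finite $E$ and $N$. Integrals such as that for $P$ are understood as limits with a smooth cut-off at large distance. The limits exist because $J$ is the curl of $h\nabla\Phi$ outside a compact set, and $r\sqrt{he}$ is integrable. The integrability of $r\sqrt{he}$ and $rh$ also removes the boundary terms at infinity in all integrations by parts below.

A solitary wave translates along the $z$-axis with speed $v$ while $n_x+in_y$ precesses as $e^{i\omega t}$. By scaling we may take $v=1$. Put $w=\tan(\theta/2)e^{i\Phi}$ and $\zeta=r-1-iz$, with $\partial=\frac12(\partial_r+i\partial_z)$ and $\db=\frac12(\partial_r-i\partial_z)$. Equation~(\ref{ll}) becomes $\cL w=\cN(w)$, where
\begin{equation}\label{profile}
\cL=4\partial\db+\Big(\frac1r-1\Big)\partial+\Big(\frac1r+1\Big)\db-\frac{M^2}{r^2}-\omega,\qquad
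\cN(w)=\frac{8\bar w\,\partial w\,\db w-2M^2|w|^2w/r^2}{1+|w|^2}.
\end{equation}
This is the Euler-Lagrange equation of $S=E-P+\omega N$, whose first variation is
\begin{equation}\label{var}
\dot S=-8\pi\re\int r\,\frac{\cL w-\cN(w)}{(1+|w|^2)^2}\;\overline{\dot w}.
\end{equation}
Only $M^2$ enters, so in constructing solutions we may assume $M\ge0$.

Two limits of Eqn.~(\ref{profile}) will be combined. The first is that of small amplitude. Set $\omega=\frac14+\kappa^2$, just outside the spin-wave band $\omega\le\frac14$, and define
\[
\varepsilon=\sqrt2\,\kappa^{M+1},\qquad (Tu)(r,z)=\varepsilon\,e^{iz/2}r^Mu(R,Z),\qquad (R,Z)=(\kappa r,\kappa z).
\]
We regard $u$ as a function of $X\in\mathbb R^{2M+2}\times\mathbb R$, radial in the first factor. Let $\Delta$ be the Laplacian in these $d=2M+3$ dimensions. Direct substitution gives $\cL T=-\kappa^2T(1-\Delta)$ and
\begin{equation}\label{nonlin}
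-\kappa^{-2}T^{-1}\cN(Tu)=\bar u\,\frac{R^{2M}\left(u^2-4i\kappa uu_Z-4\kappa^2\nabla u\cdot\nabla u\right)-8M\kappa^2R^{2M-1}uu_R}{1+2\kappa^2R^{2M}|u|^2}.
\end{equation}
As $\kappa\to0$ the equation reduces to
\begin{equation}\label{nls}
(1-\Delta)u=R^{2M}|u|^2u .
\end{equation}
Equivalently, $U=R^Me^{iM\phi}u$ solves $\nabla^2U-U+|U|^2U=0$ in three dimensions. This describes a broad cloud of spin waves with $Q=0$.

The second limit is a thin ring of unit radius, whose cross-section is the Belavin-Polyakov soliton $w=\lambda/\zeta$ \cite{bp}. Formally, an isolated thin ring needs $\omega\simeq\frac12-M^2$, as can be read from Eqn.~(\ref{m1}) below with $\tau=0$. For $M\neq0$ this frequency lies inside the spin-wave band. We therefore place the ring inside the cloud. A background with $\db w\ne0$ favours a non-zero core size, as Brezis and Coron found for harmonic maps \cite{bc}, and this force restores the balance.

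\medskip\noindent
{\bf Theorem 1.} {\it For each integer $M$ and all sufficiently small $\kappa>0$, Eqn.~(\ref{ll}) has a solitary wave in ${\cal C}_M$ with $v=1$ and $\omega=\frac14+\kappa^2$. It is smooth, and $\bn-\zh$ decays exponentially with all its derivatives. It takes the value $-\zh$ on exactly one circle, and it has $Q=1$ and ${\cal H}=M$.

For $M\geq0$, as $\kappa\to0$, one has $w=T[u+o(e^{-|X|/2})]$ outside a fixed small disc about $\zeta=0$. Here $u$ is a positive ground state of Eqn.~(\ref{nls}), possibly depending on $\kappa$. In the variable $\zeta'=\zeta/\lambda$ the core converges to $w=1/\zeta'$, where}
\begin{equation}\label{core}
\lambda=\frac{\sqrt2\,u(0)+o(1)}{(M-\frac12)(M+1)}\;\frac{\kappa^{M+1}}{\ln(1/\kappa)} .
\end{equation}

The second result concerns the least energy at given $P,N>0$. By scaling, this is $N^{1/3}$ times a function of $p=P/N^{2/3}$. Define
\begin{equation}\label{law}
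{\cal E}(p)=\min_{0\le p_1\le p}\left[4\pi\sqrt{p_1}+(p-p_1)^2\right].
\end{equation}
At large $p$ one has ${\cal E}(p)=4\pi\sqrt p-\pi^2/p+O(p^{-5/2})$.

\medskip\noindent
{\bf Theorem 2.} {\it There is a constant $p_0$, independent of $M$, such that every configuration in ${\cal C}_M$ with $M\ne0$ and $p\ge p_0$ satisfies $E>N^{1/3}{\cal E}(p)$. For $p\geq p_0$ and each ${\cal H}\neq0$, the infimum of $E$ over axisymmetric configurations with the given $P$, $N$ and ${\cal H}$ equals $N^{1/3}{\cal E}(p)$. It is therefore not attained.}
\medskip

We begin the proof of Theorem~1 with the cloud. All functions in this proof are taken to be invariant under reflection of $z$ combined with complex conjugation. Every operation used preserves this symmetry, and function spaces are real vector spaces. Let $\cB_0$ be the space of functions with finite norm $\sup e^{|X|/2}|u|$, and $\cB$ the space of $C^1$ functions with finite norm $\sup e^{|X|/2}(|u|+|\nabla u|)$. The kernel of $G=(1-\Delta)^{-1}$ is bounded by $C|X|^{2-d}e^{-3|X|/4}$, and its gradient by $C|X|^{1-d}e^{-3|X|/4}$. Hence $G$ maps $\cB_0$ boundedly into $\cB$, and
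\begin{equation}\label{green}
|Gj|+\kappa|\nabla Gj|\le C\kappa^2e^{-|X|/2}\sup|j|\qquad\text{if $j$ is supported in } |X|\le2\kappa .
\end{equation}

Use the scalar product $\langle u,u'\rangle=\re\int\bar uu'R^{2M+1}dR\,dZ$, and put $\|u\|^2=\langle u,u\rangle+\langle\nabla u,\nabla u\rangle=\|U\|_{H^1}^2/2\pi$. Equation~(\ref{nls}) is $I'(u)=0$, with
\[
I(u)=\tfrac12\|u\|^2-\tfrac14\langle u,R^{2M}|u|^2u\rangle .
\]
Ground states are the minimisers of $I$ on the Nehari set $\{u\ne0,\ I'(u)u=0\}$. Call the minimum $I_0$, and let $K$ be the set of positive ground states. We need the standard facts that $K$ is non-empty and compact in $\cB$, and that every ground state lies in $\pm K$.

To recall why these hold, note that the problem amounts to minimising $\|U\|_{H^1}/\|U\|_{L^4}$ at twist $M$. By concentration-compactness \cite{lions}, normalised minimising sequences are precompact in $H^1$ up to translations in $Z$. Escape from the axis is impossible, since a unit ball at distance $R$ from it carries a fraction $O(1/R)$ of the norm. Cutting $|U|$ by the plane that bisects $\int|U|^4$ and reflecting the better half shows that the symmetry does not raise the minimum. The symmetry also keeps the translations bounded. If $u$ is a minimiser, so is $|u|$. The maximum principle in $\mathbb R^d$ gives $|u|>0$, and then $u$ has constant phase. Finally, elliptic estimates bound each derivative of $U$ by $Ce^{-3|X|/4}$, uniformly on $K$. Taylor's formula at the axis transfers these bounds to $u$, which gives compactness in $\cB$.

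We do not assume that the ground states are unique or non-degenerate. Instead we reduce to finitely many variables. Choose linearly independent smooth functions $q_1,q_2,\dots$, compactly supported in $R>0$, with dense span in $L^2$. Let $\Pi u=(\langle q_j,u\rangle)_{j\le k}$. By Rellich's theorem and the uniform decay of $K$, we can fix $k\geq2$ so large that
\begin{equation}\label{hess}
I''(u)[u',u']\ge\tfrac12\|u'\|^2\qquad(u\in K,\ \Pi u'=0).
\end{equation}
Since $I''(u)[u,u]=-2\|u\|^2$, it follows that $\Pi u\ne0$ on $K$. For $c\in\mathbb R^k$, $t>0$ and a unit vector $\xi\in\mathbb R^k$, define
\begin{equation}\label{psi}
\Psi(u,c,t;\xi)=\Big(u-G\big[R^{2M}|u|^2u+c\cdot q\big],\ \ \Pi u-t\xi,\ \ c\cdot\xi\Big).
\end{equation}
Each $u\in K$ gives a zero of $\Psi$ with $c=0$, and we identify $K$ with this set of zeros.

At these zeros the derivative of $\Psi$ in $(u,c,t)$ is invertible. It is a compact perturbation of the identity, so it suffices to check injectivity. A null vector satisfies $I''(u)\dot u=\dot c\cdot q$ and $\dot c\cdot\xi=0$, with $\dot u=su+u'$, $s=\dot t/t$ and $\Pi u'=0$. Pairing with $su-u'$ gives $s^2I''(u)[u,u]=I''(u)[u',u']$. By (\ref{hess}) both sides vanish. Hence $\dot u$, $\dot t$ and $\dot c$ are zero.

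The zeros of $\Psi$ near $K$ therefore form a manifold on which $\xi$ is a local co-ordinate and $u(0)>0$. On this manifold $I'(u)u=t\,c\cdot\xi=0$. Thus $I\ge I_0$, with equality only on $K$, and
\begin{equation}\label{dI}
dI=t\,c\cdot d\xi .
\end{equation}
Cover $K$ by the interiors of finitely many closed co-ordinate balls centred on $K$, and let ${\cal U}$ be a connected component of their union. The minimum of $I$ on ${\cal U}$ is strictly less than its minimum on the boundary of ${\cal U}$.

We now insert the ring, dividing the equation into an inner and an outer part in the manner of Ref.~\cite{ddw}. Fix a small $\delta<\frac12$ and let $D$ be the disc $|\zeta|\le\delta$. Let $\chi(|\zeta|)$ be a smooth cut-off, equal to $1$ for $|\zeta|\le\delta/2$ and supported in the interior of $D$. Set
\[
L=\ln(1/\varepsilon),\qquad\lambda_0=\varepsilon/L,\qquad\sigma=(|\zeta|^2+\lambda_0^2)^{1/2}.
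\]
The new unknowns are real numbers $\ell,\alpha$ and a function $y\in C^1(D)$, measured in the norm $\sup\,(|y|+\sigma|\nabla y|)/(\lambda_0\sigma^{1/2})$. Define
\begin{gather*}
\lambda=\lambda_0\ell,\qquad a=\lambda_0\alpha,\qquad\eta=\zeta-a,\qquad\rho^2=|\eta|^2+\lambda^2,\\
f=\eta-\lambda y,\qquad g_1=\lambda+\bar\eta y,\qquad Y=g_1/f .
\end{gather*}
Thus $y$ describes a small deformation of the soliton $\lambda/\eta$ that is regular at its pole. Our ansatz is
\begin{equation}\label{ansatz}
w=\psi+\chi Y,\qquad\psi=T(u+\tilde u),\qquad\tilde u=\kappa^{-2}GT^{-1}[\cL,\chi]Y .
\end{equation}
The correction $\tilde u$ is chosen so that $\cL T\tilde u=-[\cL,\chi]Y$. We shall solve
\begin{gather}
\cL Y=\cN(\psi+Y)\quad\text{in }D,\label{inner}\\
u=G\Big\{\kappa^{-2}T^{-1}\big[\chi\cN(\psi+Y)-\cN(w)\big]+(1+|\psi|^2)^2c\cdot q\Big\},\qquad\Pi(u+\tilde u)=t\xi,\qquad c\cdot\xi=0.\label{outer}
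\end{gather}
For small $\kappa$ the supports of the $Tq_j$ are disjoint from $D$. These equations then imply
\begin{equation}\label{proj}
\cL w-\cN(w)=-\kappa^2(1+|w|^2)^2\,T(c\cdot q).
\end{equation}

In the estimates that follow, the unknowns $(u,c,t,\ell,\alpha,y)$ range over a fixed bounded set on which $|\ell|$ is bounded away from zero. A quantity is called $O(m)$ if both it and its derivative with respect to the unknowns are bounded by $Cm$. The constant $C$ is independent of $\delta$, once $\kappa$ is small in terms of $\delta$. We write $o(m)$ if the constant tends to zero as $\kappa\to0$ at fixed $\delta$. These bounds obey the usual product rules. For example, $\lambda$ and $a$ are $O(\lambda_0)$, while $\eta=O(\sigma)$ and $\rho^{\pm1}=O(\sigma^{\pm1})$.

Consider the outer equation first. On the annulus $\delta/2\le|\zeta|\le\delta$, the functions $Y$, $\nabla Y$ and $[\cL,\chi]Y$ are at most $\lambda_0$ times a constant depending on $\delta$, so they are $o(\varepsilon)$. By (\ref{green}), both $\tilde u$ and $\kappa\nabla\tilde u$ are $o(e^{-|X|/2})$. Outside $D$, Eqn.~(\ref{nonlin}) then shows that the source in (\ref{outer}) equals $R^{2M}|u|^2u+c\cdot q+o(1)$ in $\cB_0$. Inside $D$ the source vanishes for $|\zeta|<\delta/2$ and is $O(\varepsilon^2/\kappa^2)=O(1)$ elsewhere. By (\ref{green}), a bounded source in this region contributes $O(\kappa)$ in $\cB$. Equations~(\ref{outer}) therefore take the form
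\begin{equation}\label{outer2}
\Psi(u,c,t;\xi)=o(1).
\end{equation}
On $D$ we also have
\begin{equation}\label{tau}
\psi,\ \nabla\psi=O(\varepsilon),\qquad\db\psi=\tau+O(\varepsilon\sigma+\varepsilon\kappa),\qquad\tau=\tfrac12\varepsilon\left[(M+\tfrac12)u(0)+o(1)\right],
\end{equation}
where $\tau$ is independent of $\zeta$. For the part $Tu$ this follows by differentiation. The part $T\tilde u$ is $o(\varepsilon)$ in $C^1(D)$ and solves $\cL T\tilde u=0$ for $|\zeta|<\delta/2$. By interior estimates, its gradient differs from its value at $\zeta=0$ by $o(\varepsilon\sigma)$.

For the inner equation, put $g=g_1+\psi f$, so that $\psi+Y=g/f$. Let
\begin{gather*}
\Sigma=|f|^2+|g|^2,\qquad\Gamma=(\bar f\partial f+\bar g\partial g)/\Sigma,\\
A=f^2\partial Y=\rho^2\partial y-\lambda-\bar\eta y,\qquad B=f^2\db Y=\db(\rho^2y)-\lambda y^2 .
\end{gather*}
We multiply (\ref{inner}) by $f^2$ and use the identity
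\[
\frac{\overline{(g/f)}\,\partial(g/f)}{1+|g/f|^2}=\Gamma-\frac{\partial f}{f}=\frac{\bar g\,(A+f^2\partial\psi)}{f\Sigma}.
\]
The result has no singularity at the zero of $f$:
\begin{equation}\label{hom}
4\partial B-8\Gamma B-\frac{8f\bar g}{\Sigma}(A+f^2\partial\psi)\db\psi+\Big(\frac1r-1\Big)A+\Big(\frac1r+1\Big)B-\Big(\frac{M^2}{r^2}+\omega\Big)fg_1+\frac{2M^2|g|^2fg}{r^2\Sigma}=0 .
\end{equation}
The bounds on $y$ and $\psi$ give
\begin{gather*}
f=\eta+O(\lambda_0^2\sigma^{1/2}),\qquad g_1=\lambda+O(\lambda_0\sigma^{3/2}),\qquad g=\lambda+O(\varepsilon\sigma),\qquad\Sigma=\rho^2[1+O(\varepsilon)],\\
\Gamma=\bar\eta/\rho^2+O(\varepsilon/\sigma),\qquad A=-\lambda+O(\lambda_0\sigma^{3/2}),\qquad B=O(\lambda_0\sigma^{3/2}).
\end{gather*}
The terms of (\ref{hom}) are then as follows:
\begin{align*}
\text{first and second:}\quad&4\rho^4\partial\big[\rho^{-4}\db(\rho^2y)\big]+O(\lambda_0^3+\varepsilon\lambda_0\sigma^{1/2}),\\
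\text{third:}\quad&8\lambda^2\tau\eta/\rho^2+O(\varepsilon^3+\varepsilon^4/\sigma+\varepsilon\kappa\lambda_0^2/\sigma),\\
\text{fourth to sixth:}\quad&\lambda(a+\re\eta)-(M^2+\omega)\lambda\eta+O(\lambda_0\sigma^{3/2}),\\
\text{seventh:}\quad&2M^2\lambda^3\eta/\rho^2+O(\varepsilon^3+\varepsilon^4/\sigma).
\end{align*}
Now $\sigma\ge\lambda_0$ and $\varepsilon=L\lambda_0$, while $L\lambda_0^{1/2}$, $L^4\lambda_0$ and $L\kappa$ tend to zero. So Eqn.~(\ref{hom}) reads
\begin{gather}
4\rho^4\partial\big[\rho^{-4}\db(\rho^2y)\big]+F=0,\qquad F=F_0+O(\lambda_0\sigma^{3/2})+o(\lambda_0^{3/2}\sigma^{1/2}),\label{F}\\
F_0=\lambda a+\lambda\re\eta-(M^2+\omega)\lambda\eta+(8\tau+2M^2\lambda)\lambda^2\eta/\rho^2 .\nonumber
\end{gather}
Here $F$ involves no derivatives of $y$ beyond the first. We extend it by zero outside $D$.

The operator in (\ref{F}) can be inverted by two Cauchy transforms. To define them, measure lengths in units of $\lambda_0$, so that $\sigma^2=1+|\zeta|^2$. Put
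\begin{gather*}
j^\sharp=j-\frac{2}{\pi\sigma^6}\Big(\int_{\mathbb C}j+\zeta\int_{\mathbb C}\bar\zeta'j(\zeta')\Big),\qquad
C_1j=\frac1\pi\int_{\mathbb C}\frac{j^\sharp(\zeta')}{\bar\zeta-\bar\zeta'},\\
C_2j=\frac1\pi\int_{|\zeta'|\le1}\frac{j(\zeta')}{\zeta-\zeta'}+\frac1\pi\int_{|\zeta'|>1}\Big(\frac{\zeta}{\zeta'}\Big)^3\frac{j(\zeta')}{\zeta-\zeta'} .
\end{gather*}
Then $\partial C_1j=j^\sharp$ and $\db C_2j=j$. Both $\int j^\sharp$ and $\int\bar\zeta j^\sharp$ vanish, so a factor $(\bar\zeta'/\bar\zeta)^2$ may be inserted in the integral for $C_1$. Also $\int_{\mathbb C}|\zeta'|^{-3/2}|\zeta-\zeta'|^{-1}=C|\zeta|^{-1/2}$. It follows that
\[
|j|\le\sigma^{-7/2}\ \Rightarrow\ |C_1j|\le C\sigma^{-5/2},\qquad\quad|j|\le\sigma^{3/2}\ \Rightarrow\ |C_2j|\le C\sigma^{5/2}.
\]
If $|j|\le\sigma^{-7/2}$, the function $\varphi=C_2(\rho^4C_1j)$ thus obeys $|\varphi|\le C\sigma^{5/2}$. Moreover $\partial\db\varphi=\rho^4j^\sharp+2\rho^2\bar\eta\,C_1j$ is bounded by $C\sigma^{1/2}$. The interior gradient estimate on discs of radius $\sigma/2$ gives $|\nabla\varphi|\le C\sigma^{3/2}$. All these bounds are homogeneous, so they hold in the original units too.

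Equation~(\ref{F}) is therefore satisfied if
\begin{equation}\label{yfix}
y=-\tfrac14\rho^{-2}C_2\big[\rho^4C_1(\rho^{-4}F)\big],\qquad m_0\equiv\int_D\frac{F}{\rho^4}=0,\qquad m_1\equiv\int_D\frac{\bar\eta F}{\rho^4}=0 .
\end{equation}
By (\ref{F}) we have $F=[O(\delta^{1/2})+o(1)]\lambda_0\sigma^{1/2}$. The right-hand side of the equation for $y$ is consequently $O(\delta^{1/2})+o(1)$ in the norm chosen for $y$.

The two moments are real by symmetry. The remainders in (\ref{F}) contribute $o(1)$ to $m_0$ and $O(\lambda_0)$ to $m_1$. In $m_0$, the integral of $F_0/\rho^4$ can be extended to the whole plane at a cost $o(1)$. Every term of $F_0$ except $\lambda a$ is odd in $\eta$, and $\int_{\mathbb C}\rho^{-4}=\pi/\lambda^2$. Hence
\begin{equation}\label{m0}
m_0=\pi\alpha/\ell+o(1).
\end{equation}
For $m_1$ we use $\lambda^2\int_D|\eta|^2\rho^{-6}=\pi/2+o(1)$, together with
\[
\int_D|\eta|^2\rho^{-4}=2\pi\ln(\delta/\lambda_0)+O(1),\qquad\int_D\bar\eta^2\rho^{-4}=O(1).
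\]
The last two formulae follow on replacing $\eta,\rho$ by $\zeta,\sigma$, which changes the integrands by $O(\lambda_0/\sigma^3)$. The terms of $F_0$ containing $\lambda a$ and $\lambda^3$ contribute $O(\lambda_0)$. Since $\ln(\delta/\lambda_0)=L[1+o(1)]$, we obtain
\begin{equation}\label{m1}
m_1=4\pi\tau-2\pi\big(M^2+\omega-\tfrac12\big)\lambda L+o(\varepsilon)=2\pi\big(M+\tfrac12\big)\varepsilon\Big[u(0)-\big(M-\tfrac12\big)\ell+o(1)\Big].
\end{equation}

Collecting (\ref{outer2}) and (\ref{yfix})--(\ref{m1}), the whole system has the form
\begin{equation}\label{system}
\Psi(u,c,t;\xi)=o(1),\qquad\big(M-\tfrac12\big)\ell-u(0)=o(1),\qquad\alpha=o(1),\qquad y=O(\delta^{1/2})+o(1).
\end{equation}
When the right-hand sides are dropped, each point of ${\cal U}$ gives a solution, with $\ell=u(0)/(M-\frac12)\ne0$. The derivative there is invertible, uniformly on the compact set ${\cal U}$. The right-hand sides are small together with their derivatives. We choose first $\delta$ and then $\kappa$ small. The contraction principle then gives a unique solution of (\ref{system}) in a ball of fixed small radius about each unperturbed solution. By uniqueness and the implicit function theorem, it is a $C^1$ function on ${\cal U}$. Its components $(u,c,t,\ell,\alpha)$ differ from the unperturbed ones by $o(1)$, because $y$ does not occur on the left of the first three equations.

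It remains to make $c$ vanish. Regard the action $S$ of the configuration (\ref{ansatz}) as a function on ${\cal U}$. Equations~(\ref{var}), (\ref{outer}) and (\ref{proj}) give the exact formula
\[
dS=8\pi\kappa^2\varepsilon^2\kappa^{-2M-3}\,c\cdot d\,\Pi(u+\tilde u)=16\pi\kappa\,t\,c\cdot d\xi .
\]
Comparison with (\ref{dI}) shows that $dS/(16\pi\kappa)$ converges uniformly to $dI$. After subtraction of a constant, $S/(16\pi\kappa)$ therefore converges uniformly to $I$ on ${\cal U}$. For every small $\kappa$ it has an interior minimum. At that point $c\cdot d\xi=0$ and $c\cdot\xi=0$, so $c=0$. By (\ref{proj}), $w$ solves $\cL w=\cN(w)$.

Since $\Sigma>0$, the corresponding field $\bn$ is Lipschitz. Off the axis it is locally in $W^{2,2}$, also at the zero of $f$, and it solves the solitary-wave equation almost everywhere. The axis has zero capacity, so $\bn$ is a Lipschitz weak solution on $\mathbb R^3$ of a semilinear elliptic system. It is therefore smooth, and the exponential decay of $u+\tilde u$ extends to all derivatives.

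Next, $f=\zeta-a-\lambda y$ is a $C^1$-small perturbation of $\zeta$. It has exactly one zero in $D$, which is non-degenerate and has positive orientation. So $\bn=-\zh$ on a single circle, and $Q=1$. The preimage of a nearby value is a curve $f/g=se^{iM\phi}$ with $s$ small. It winds $M$ times round this circle, which gives ${\cal H}=M$. The remaining assertions follow from (\ref{ansatz}) and (\ref{system}), using $L\simeq(M+1)\ln(1/\kappa)$. This proves Theorem~1.

We turn to Theorem~2, and release the auxiliary symbols of the preceding proof. For the upper bound, cut off a Belavin-Polyakov soliton, place it on a circle of radius $r_0$ with twist $M={\cal H}$, and shrink its core. In the limit $(E,P,N)$ tends to $(8\pi^2r_0,\,4\pi^2r_0^2,\,0)$, so that $E=4\pi\sqrt P$. Far from this ring, add a wave packet with $\Phi=kz$, supported off the axis. If it has $N'$ spin reversals, its momentum is $kN'$, and its energy tends to $k^2N'$ as it is spread out. We adjust $N'$ and $k$ to meet the two constraints exactly, and optimise $r_0$. This shows that the infimum is at most $N^{1/3}{\cal E}(p)$.

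Since ${\cal H}\neq0$ forces $M\ne0$, only the strict lower bound is left. Suppose it fails along a sequence with $M\ne0$ and $p\to\infty$; the twist may vary. All limits below refer to this sequence. After rescaling we may assume that $P=4\pi^2+N/2$ and $N\to0$. Giving momentum $4\pi^2$ to the ring in (\ref{law}) shows that $E\le8\pi^2+N/4$.

We shall repeatedly use the following integration by parts, valid for any weight $\beta(r)$ with $\beta(0)=0$ and $|\beta'|\le Cr$:
\begin{equation}\label{parts}
\int\beta J\cos\theta=\frac12\int\beta'\sin^2\theta\;\Phi_z .
\end{equation}
Dilate the configuration by a factor $s\in[\frac12,2]$. The quantity $E-P+N/4$ then takes the value
\begin{equation}\label{upper}
S=sE-s^2P+\tfrac14s^3N\le4\pi^2-(s-1)^2\big(4\pi^2-\tfrac14sN\big)\le4\pi^2 .
\end{equation}
Next replace $\Phi$ by $\Phi-z/2$. From here on, $\theta,\Phi,h,e$ and $J$ refer to the new configuration. It has energy $sE+o(1)$ and momentum $s^2P-s^3N/2$. By (\ref{parts}), $\pi\int r^2hJ$ differs from this momentum by $O(\sqrt N)$. By continuity we can therefore choose $s\to1$ so that
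\begin{equation}\label{norm}
\int r^2hJ=4\pi,\qquad\int re\le4\pi+o(1).
\end{equation}
Before the change of phase, the two densities were $e+\frac12\sin^2\theta\,\Phi_z+\frac18\sin^2\theta$ and $J-\frac12h_r$. Inserting these in (\ref{epn}) and using (\ref{parts}) gives
\begin{equation}\label{S}
\frac S{2\pi}=\int\Big(re+\frac{M^2\sin^2\theta}{2r}-\frac{rh^2}8-\frac{r^2hJ}2\Big).
\end{equation}

We bound (\ref{S}) by a weighted form of the inequality $e\ge J$. Define
\[
\mu=\frac{4r^2}{(1+r)^2},\qquad b=\mu-\frac{r^2}2,\qquad\cD=\int\Big(re-\mu J+\frac{\sin^2\theta}r\Big),\qquad W=\int rh^2 .
\]
One has $\mu'=8r/(1+r)^3$ and $\mu''=8(1-2r)/(1+r)^4$. The number $\cD$ is positive and bounded, and $W\to0$. With $x=\theta_r+\sin\theta\,\Phi_z$, we have the two pointwise bounds
\begin{equation}\label{point}
re-\mu J\ge(r-\mu)e=\Big(\frac{r-1}{r+1}\Big)^2re,\qquad re-\mu J\ge\tfrac14(r+\mu)x^2 .
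\end{equation}
In (\ref{S}) write $-\frac12r^2hJ=bhJ-\mu J+\mu J\cos\theta$. Apply (\ref{parts}) to the last term, and add $0=\frac12\int(\mu'h_r+\mu''h)$. This gives
\[
\int\mu J\cos\theta=\int\Big[\tfrac12\mu'x\sin\theta+\tfrac14\mu''(\sin^2\theta+h^2)\Big].
\]
By (\ref{point}), and since $r+\mu\ge2\mu$,
\[
\tfrac23(re-\mu J)+\tfrac12\mu'x\sin\theta\ \ge\ -\frac{3\mu'^2\sin^2\theta}{8(r+\mu)}\ \ge\ -\frac{3\sin^2\theta}{(1+r)^4}.
\]
The total coefficient of $\sin^2\theta/r$ is then at least
\[
\frac{M^2}2-\frac{4r^2+r}{(1+r)^4}\ \ge\ \frac12-\frac14-\frac{27}{256}\ >\ \frac18 .
\]
This is the step at which the twist is essential. Using also $\mu''\ge-16r$, we arrive at
\begin{equation}\label{key}
\frac S{2\pi}\ge\frac{\cD}8-5W+\int bhJ .
\end{equation}
We shall prove that $W=o(\cD)$ and that $\int bhJ\ge2\pi-o(\cD)$. Together these contradict (\ref{upper}).

Both estimates rest on counting preimages. View the profile as a map from the half-plane to the sphere; it equals $\zh$ on the axis. A regular value $\nu\ne\zh$ has finitely many preimages, at radii $r_1\ge r_2\ge\dots$, each carrying the sign of $J$. For a weight $\beta$ as in (\ref{parts}), and a compact subset $\Lambda$ of the sphere that avoids $\zh$,
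\begin{equation}\label{jac}
\int_\Lambda\Big|4\pi\sum_i\pm\beta(r_i)-\int\beta hJ\Big|\,d\nu\le C_\Lambda\int|\beta'|\,h^{3/2}e^{1/2}.
\end{equation}
To see this, note that $h$ has integral $4\pi$ over the sphere. The Green function of the sphere thus gives a one-form whose exterior derivative has density $h-4\pi\delta_\nu$, and whose size is at most $C/|\bn-\nu|$. Near $\zh$ it differs from $\frac12h^2d\Phi$ by an exact form, which we remove with a cut-off. Its size is then at most $C_\Lambda h^{3/2}/|\bn-\nu|$. We pull it back, apply Stokes' theorem with the weight $\beta$, and integrate over $\nu$. This yields (\ref{jac}).

For $\beta=r^2$ the right-hand side of (\ref{jac}) is $O(\sqrt W)$. By (\ref{norm}), $\sum\pm r_i^2\to1$ in measure on the sphere. On the other hand, $(\sum r_i)^2\ge\sum\pm r_i^2$, and the area formula gives $\int(\sum r_i)\,d\nu=\int r|J|\le4\pi+o(1)$. Hence $\sum r_i\to1$ in $L^1$. Since $r_1\sum r_i\ge\sum r_i^2$, we conclude that $r_1\to1$ and $\sum_{i\ge2}r_i\to0$ in measure. Outside a set of vanishing measure, $r_1$ carries a positive sign. Applying the area formula again, we find for every $\gamma>0$ that
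\begin{equation}\label{conc}
\int r(e-|J|)\to0,\qquad\int_{|r-1|>\gamma}re\to0 .
\end{equation}

To estimate $W$, let $V$ be the integral of $h$ over the strip $|r-1|<\frac12$. From $2h=\sin^2\theta+h^2$ we have $V\le C(\cD+W)$. Let $f$ be $\sin(\theta/2)$ times a cut-off in $r$ that vanishes for $|r-1|\le\frac18$ and equals $1$ for $|r-1|\ge\frac14$. By (\ref{point}), $\|\nabla f\|_2^2\le C(\cD+V)$ in three dimensions. The Gagliardo-Nirenberg inequality $\|f\|_4^4\le C\|f\|_2\|\nabla f\|_2^3$ gives
\begin{equation}\label{far}
\int_{|r-1|\ge1/4}rh^2\le C\sqrt N\,(\cD+V)^{3/2}=o(\cD+V).
\end{equation}

Near the ring we use the slow decay of a unit-flux core. Let $\Theta$ be $\theta$ times a cut-off in $r$, with values in $[0,1]$, that equals $1$ for $|r-1|\le\frac14$ and is supported in the strip. Let $m(t)$ be the area of the set where $\tan(\Theta/2)>t$. It is finite and positive. We have $\big||\nabla\theta|^2-e\big|\le2\sqrt{e(e-|J|)}$. For fixed $0<t<t_1\le1$, Eqn.~(\ref{conc}) and the area formula therefore give
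\[
\int_{t<\tan(\Theta/2)<t_1}\big|\nabla\ln\tan(\Theta/2)\big|^2\ \longrightarrow\ \int_{t<\tan(\theta/2)<t_1}\frac{d\nu}{\sin^2\theta}=2\pi\ln\frac{t_1}t .
\]
By symmetrisation \cite{ps}, a planar condenser whose inner and outer boundaries enclose areas $m(t_1)$ and $m(t)$ has capacity at least $4\pi/\ln[m(t)/m(t_1)]$. The integral on the left is at least this capacity times $\ln^2(t_1/t)$. Hence $\liminf m(t)/m(t_1)\ge(t_1/t)^2$.

Now $V\ge\int(1-\cos\Theta)\ge\int_0^{t_1}t\,m(t)\,dt$. Since $\int_0^{t_1}dt/t$ diverges, Fatou's lemma gives $m(t_1)=o(V)$. It follows that
\[
\int_{|r-1|\le1/4}h^2\le2t_1^2V+4m(t_1)=[2t_1^2+o(1)]V .
\]
As $t_1$ is arbitrary, this integral is $o(V)$. Together with (\ref{far}) we have $W=o(\cD+V)=o(\cD+W)$, and so $W=o(\cD)$.

Finally we estimate $\int bhJ$. The weight $b$ satisfies
\[
b(1)=\tfrac12,\qquad b'(1)=0,\qquad|b|\le4r^2,\qquad|b'|\le7r\,\frac{|r-1|}{r+1}.
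\]
By (\ref{point}), the right-hand side of (\ref{jac}) for $\beta=b$ is at most $C\sqrt{\cD W}=o(\cD)$. Also by (\ref{point}), the integral over $\nu$ of $\sum_{r_i<1/2}r_i$ is at most $9\cD$. Chebyshev's inequality now lets us choose, for each member of the sequence, a regular value $\nu$ in the southern hemisphere such that
\[
\Big|4\pi\sum\pm b(r_i)-\int bhJ\Big|=o(\cD),\qquad\Big|\sum\pm r_i^2-1\Big|\le C\sqrt W,\qquad\sum_{r_i<1/2}r_i\le C\cD .
\]
We may require in addition that $r_1\to1$ with positive sign, and that $\sum_{i\ge2}r_i\to0$. Then $\sum_{i\ge2}r_i^2=o(\cD)$, and consequently $(r_1-1)^2\le CW+o(\cD)=o(\cD)$. Therefore
\[
\int bhJ=4\pi b(r_1)+o(\cD)=2\pi+o(\cD).
\]
Inequality (\ref{key}) becomes $S/2\pi\ge2\pi+[\frac18-o(1)]\cD>2\pi$, contrary to (\ref{upper}). This proves Theorem~2.

Theorem~2 shows that the ${\cal H}=1$ branch of Ref.~\cite{cooper} cannot continue to large momentum as a branch of global minima in an infinite sample. There is also a numerical coincidence at small momentum. The function (\ref{law}) first drops below the spin-wave energy $p^2$ at $p=\frac32(2\pi)^{2/3}\simeq5.11$, and the crossing reported for that branch is $5.1$. This suggests that the computed state was close to a collapsed ring, held open by spin waves confined in the simulation box. We have not proved this: our $p_0$ is not explicit, and Theorem~2 does not exclude local minima.

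In the rings of Theorem~1 the spin waves confine themselves, so that neither a boundary nor an anisotropy is needed. Their $E$, $P$ and $N$ are dominated by the cloud and are all of order $1/\kappa$, so these rings are not global energy minima. We make no claim about their stability. Whether the isotropic ferromagnet has a {\it stable} twisted ring, perhaps on the continuation of these families to larger $\kappa$, remains open.

\end{document}
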